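\documentclass[12pt]{amsart}
\usepackage[a4paper]{geometry}
\usepackage{amsmath, amssymb}

\def\zz{\mathbb{Z}}
\def\rr{\mathbb{R}}
\def\nn{\mathbb{N}}
\DeclareMathOperator{\Area}{Area}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem{question}[thm]{Question}

\title[Dehn functions and types of carets]{Dehn functions of Thompson's groups with several types of carets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We study the Dehn functions of Stein's groups and of Brin's group $2V$, whose tree diagrams have more than one type of caret. By counting the moves that interchange two types, we prove that $F_{2,3}$, $T_{2,3}$, $V_{2,3}$ and $2V$ have exponential Dehn function. We then show that for three or more pairwise coprime arities, one of them equal to $2$, Stein's groups have polynomially bounded Dehn function. As a corollary, $F_{2,3}$ is quasi-isometric neither to $F$ nor to $F_{2,3,5}$, and $2V$ is not quasi-isometric to $V$.
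\end{abstract}

\section*{Introduction}

Thompson's groups $F$, $T$ and $V$ have polynomially bounded Dehn functions, by a theorem of Guba \cite{guba1}, and for $F$ and $T$ the Dehn function is quadratic \cite{guba2,mig}. Much less is known about the members of the family whose diagrams need several types of carets. Two standard examples are Stein's group $F_{2,3}$ of piecewise linear homeomorphisms of $[0,1]$ with slopes $2^i3^j$ and breakpoints in $\zz[1/6]$, see \cite{stein}, and Brin's simple group $2V$, in which a square can be halved in two directions \cite{brin1}. This paper determines the Dehn functions of both.

Wladis \cite{wladis} and Burillo and Cleary \cite{bc} showed that in these groups a short word can need exponentially many carets. Birget \cite{birget2} proved that the word problem of $2V$ is coNP-complete, so a polynomial Dehn function would imply $\mathrm{NP}=\mathrm{coNP}$. Zaremsky \cite{zar} constructed finitely presented simple groups with at least exponential Dehn function, using R\"over--Nekrashevych groups built from Baumslag--Solitar groups. For $2V$ and for Stein's groups with several types of carets, we know of no earlier unconditional superpolynomial lower bound, and of no polynomial upper bound.

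Our starting point is the work of Burillo, Nucinkis and Reeves \cite{bnr} on the golden ratio group $F_\tau$. They organise the nodes of a tree by levels, switch the type of a caret by local \emph{basic moves}, and obtain a presentation by joining two trees for the same subdivision through such moves. The analogous moves for our groups appear already in \cite{stein,brin1}. We make this scheme quantitative, and find that the Dehn function is governed by the number of basic moves that cannot be avoided.

Sections \ref{defs} and \ref{comb} set up the combinatorics. In Section \ref{lower} we exhibit short relations that need exponentially many moves, and Sections \ref{words} and \ref{upper} give the matching upper bound.

{\bf Theorem \ref{exp}} {\it The groups $F_{2,q}$, $T_{2,q}$ and $V_{2,q}$, for odd $q\ge3$, and the group $2V$ have exponential Dehn function.}

In Section \ref{three} we show that a third type of caret changes the answer for Stein's groups.

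{\bf Theorem \ref{poly}} {\it Let $k\ge3$, and let $n_1=2,n_2,\dots,n_k\ge2$ be pairwise coprime. Then $F_{n_1,\dots,n_k}$, $T_{n_1,\dots,n_k}$ and $V_{n_1,\dots,n_k}$ have polynomially bounded Dehn function.}

The pattern resembles that of $SL_n(\zz)$, whose Dehn function is exponential for $n=3$ \cite{epstein} and quadratic for $n\ge5$ \cite{young}. In both cases horospheres are responsible, and Lemma \ref{horo} is a version of the filling arguments of Gromov \cite{gromov} and Dru\c tu \cite{drutu}. Bounding area from below by a cochain is a standard method, see \cite{gersten}. The geometry of the orbits of $F_{2,3}$ was also used by Hyde, Skipper and Zaremsky \cite{hsz}, to show that this group does not embed in $V$. Background on tree diagrams can be found in \cite{cfp}.

\section{Definitions and first properties}\label{defs}

Maps act on the right and are composed from left to right. Fix $k\ge2$ and integers $n_1=2,n_2,\dots,n_k\ge2$, and put $n=n_1\cdots n_k$. We treat two settings together.
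\begin{itemize}
\item[(S)] The $n_i$ are pairwise coprime and $\Omega=[0,1)$. A caret of type $i$ cuts an interval into $n_i$ equal half-open intervals.
\item[(B)] We have $k=2$, $n_2=2$ and $\Omega=[0,1)^2$. A caret of type $i$ cuts a rectangle in two by halving its $i$-th side.
\end{itemize}

A \emph{cell} of \emph{level} $d\in\nn^k$ is a piece obtained from $\Omega$ by cutting $d_i$ times with a caret of type $i$, for each $i$. The cells of level $d$ do not depend on the order of the cuts. They partition $\Omega$, and each has measure $\prod n_i^{-d_i}$. Levels are compared coordinatewise, and an integer $D$ used as a level means $(D,\dots,D)$.

For a cell $C$, let $\kappa_C\colon C\to\Omega$ be the affine bijection given by an increasing map in each coordinate. A map is \emph{canonical} on $C$ if it agrees there with $\kappa_C\kappa_{C'}^{-1}$ for some cell $C'$. It is then canonical on the cells of higher level inside $C$.

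A finite tree of carets partitions $\Omega$ into cells, its \emph{leaves}. A \emph{tree pair diagram} consists of two trees and a bijection between their leaves, and represents the map taking each leaf canonically to its partner. A bijection of $\Omega$ has such a diagram if and only if it is canonical on all cells of some level. Indeed, in that case the cells can be cut further until their images all have the same level.

In setting (B) these bijections form the group $2V$. In setting (S) they form the group $V_{n_1,\dots,n_k}$. Putting $A=\zz[1/n]$ and $P=\langle n_1,\dots,n_k\rangle$, it consists of the right-continuous piecewise affine bijections with slopes in $P$ and finitely many breakpoints, which lie in $A$ together with their images. The homeomorphisms of the circle $\rr/\zz$ in it form $T_{n_1,\dots,n_k}$, and the increasing maps form $F_{n_1,\dots,n_k}$. From now on $G$ is any one of these groups. It is finitely presented \cite{stein,brin2}.

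Given a finite presentation, the area of a word $w$ representing the identity is the least number of conjugates of relators and their inverses whose product is freely equal to $w$. The area of a loop in the Cayley graph is that of its label. The Dehn function $\delta(m)$ is the largest area of such a word of length at most $m$. Up to the usual equivalence it is a quasi-isometry invariant of finitely presented groups \cite{alonso}, so we may add generators and relators when convenient. It is \emph{exponential} if it is equivalent to $2^m$.

We always take a symmetric generating set, and let $c\ge1$ be an integer such that each generator has a diagram with all leaves of level at most $c$. A generator is then canonical on every cell of level at least $c$, and changes each coordinate of the level by at most $c$. Induction on the length gives the following.

\begin{lem}\label{canon}
A product of at most $m$ generators is canonical on every cell of level $cm$, and maps it to a cell of level at most $2cm$.
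\end{lem}

\section{Combinatorics of the tree diagrams}\label{comb}

Suppose that a caret of type $j$ has carets of type $i\neq j$ at all its children. The same $n_in_j$ cells are produced by a caret of type $i$ with carets of type $j$ at all its children. Replacing one configuration by the other, and keeping the subtree attached to each of these cells, is a \emph{basic move}. It does not change the leaves. The next statement is the counterpart of the switching of carets in \cite[Section 2]{bnr}.

\begin{prop}\label{switch}
Suppose that a tree has $M$ leaves, and that the level of every leaf has positive $i$-th coordinate. Then at most $M$ basic moves make the root caret of type $i$.
\end{prop}

\begin{proof}
If the root has type $j\neq i$, the subtree at each of its children satisfies the same hypothesis. By induction we can make all their roots of type $i$, and then one more move switches the root. This uses at most one move for each caret of the original tree.
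\end{proof}

To compare the diagrams of different elements we use the graph underlying the complexes of Brown \cite{brown} and Stein \cite{stein}.

\begin{defn}
A \emph{tile} is a bijection $g\kappa_C\colon Cg^{-1}\to\Omega$, where $g\in G$ and $C$ is a cell. A \emph{tiling} is a finite set of tiles whose domains partition $\Omega$. The \emph{subtiles} of level $d$ of a tile $\psi$ are the tiles $\psi\kappa_C$ with $C$ of level $d$. To \emph{split} $\psi$ by a caret is to replace it by the subtiles given by the leaves of that caret. The graph $X$ has the tilings as vertices, and an edge for each splitting of one tile.
\end{defn}

The tilings with one tile are the sets $\{g\}$, $g\in G$. Given a tiling $v$ and any tree with $|v|$ leaves, we can match each tile $\psi$ with a leaf $C$ and glue the maps $\psi\kappa_C^{-1}$. The result is an element $g\in G$ such that $v$ consists of the tiles $g\kappa_C$. Here the matching must respect the order of the domains for $F_{n_1,\dots,n_k}$ and their cyclic order for $T_{n_1,\dots,n_k}$, and is otherwise arbitrary.

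Write $v\Rightarrow u$ if $u$ is obtained from $v$ by a sequence of splittings. Such a \emph{splitting path} is a forest, with one tree for each tile of $v$, together with an order in which its carets are applied. It has \emph{depth at most $D$} if all leaves of the forest have level at most $D$. Let $v^{(D)}$ be the tiling by all subtiles of level $D$ of tiles of $v$, so that $|v^{(D)}|=n^D|v|$.

\begin{lem}\label{mono}
\begin{enumerate}
\item If every tile of $u$ is a subtile of level at most $D$ of a tile of $v$, then $u\Rightarrow v^{(D)}$ with depth at most $D$.
\item If $v\Rightarrow u$ with depth at most $D$, then $v^{(E)}\Rightarrow u^{(E)}$ with depth at most $D$, for every $E\ge0$.
\end{enumerate}
\end{lem}

\begin{proof}
For (1), split a subtile of level $d$ into its subtiles of level $D-d$. For (2), all leaves of the forest from $v$ to $u^{(E)}$ have level between $E$ and $D+E$. Applying Proposition \ref{switch} from the roots downwards, we turn it into a forest that begins with a forest from $v$ to $v^{(E)}$.
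\end{proof}

\begin{defn}
Two tilings $v,v'$ are \emph{$D$-close} if there is a tiling $z$ with $v\Rightarrow z$ and $v'\Rightarrow z$, both with depth at most $D$. The resulting path from $v$ to $v'$ is a \emph{link} of depth $D$.
\end{defn}

For example, a tree pair diagram of a generator $s$ gives a link of depth $c$ from $\{g\}$ to $\{gs\}$. If $v$ and $v'$ are $D$-close, then Lemma \ref{mono} shows that
\begin{equation}\label{interleave}
v'^{(E)}\Rightarrow v^{(E+D)}\quad\text{with depth at most $2D$, for every $E\ge 0$.}
\end{equation}

\section{The lower bound}\label{lower}

In this section $k=2$. Let $g\in G$ and $x\in\Omega$. Suppose that $g$ is canonical on the cell of level $d$ containing $x$, with image of level $e$. Raising $d$ raises $e$ by the same amount, so $\ell(g,x)=d-e\in\zz^2$ does not depend on $d$. We have $\ell(gh,x)=\ell(g,x)+\ell(h,xg)$, and $g$ multiplies the measure of the cell by $n_1^{\ell_1(g,x)}n_2^{\ell_2(g,x)}$. Since $g$ is a bijection of $\Omega$, for every $R>0$ we get
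\begin{equation}\label{measure}
\operatorname{meas}\{x : n_1^{\ell_1(g,x)}n_2^{\ell_2(g,x)}\ge R\}\le 1/R.
\end{equation}

Fix integers $m_1,m_2\ge0$. Put $\chi_i(g,x)=0$ if $g$ is canonical on some cell containing $x$ whose level has $i$-th coordinate $m_i$, and $\chi_i(g,x)=1$ otherwise. Thus $\chi_i$ records whether more than $m_i$ carets of type $i$ are needed above $x$.

\begin{lem}\label{change}
If $s$ is a generator, $\chi_i(g,x)=0$ and $\chi_i(gs,x)=1$, then $\ell_i(g,x)>m_i-c$.
\end{lem}

\begin{proof}
Choose a cell containing $x$ on which $g$ is canonical, of level $d$ with $d_i=m_i$. Let its image have level $e$. By raising the other coordinate of $d$ we may assume that the other coordinate of $e$ is at least $c$. If also $e_i\ge c$, then $gs$ is canonical on the cell, contrary to $\chi_i(gs,x)=1$. So $e_i<c$.
\end{proof}

For a loop $w$ in the Cayley graph with successive vertices $g_0,\dots,g_r=g_0$, define
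$$
W(w,x)=\sum_{j=1}^r\frac{\chi_1(g_{j-1},x)+\chi_1(g_j,x)}2\,\bigl(\chi_2(g_j,x)-\chi_2(g_{j-1},x)\bigr).
$$
A word is regarded as a loop based at the identity. Informally, $W$ counts with signs the basic moves that have to be made at the cell of level $(m_1,m_2)$ containing $x$. One relator can account for only boundedly many such cells, and the next proposition makes this precise.

\begin{prop}\label{count}
There is a constant $K$, independent of $m_1$ and $m_2$, such that every word $w$ representing the identity satisfies
$$
n_1^{m_1}n_2^{m_2}\int_\Omega|W(w,x)|\,dx\le K\Area(w).
$$
\end{prop}

\begin{proof}
The contribution of an edge to $W$ changes sign when the edge is reversed. Hence $W(w,x)$ is a sum of $\Area(w)$ terms $\pm W(\rho,x)$, where each $\rho$ is a loop labelled by a relator, and the loops do not depend on $x$. Let $L$ bound the lengths of the relators, and let $g$ be a vertex of $\rho$.

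We have $|W(\rho,x)|\le L$, and $W(\rho,x)=0$ if $\chi_1(\cdot,x)$ or $\chi_2(\cdot,x)$ is constant on $\rho$. If neither is constant, Lemma \ref{change} gives, for each $i$, a vertex of $\rho$ at which $\ell_i>m_i-c$. As $\ell_i$ changes by at most $c$ along an edge, it follows that $\ell_i(g,x)\ge m_i-c(L+1)$ for both values of $i$. By \eqref{measure}, this happens on a set of measure at most $n^{c(L+1)}n_1^{-m_1}n_2^{-m_2}$. So $K=Ln^{c(L+1)}$ works.
\end{proof}

\begin{thm}\label{low}
If $k=2$, there are words of length $O(m)$ that represent the identity of $G$ and have area at least a positive constant times $2^m$.
\end{thm}

\begin{proof}
Take $(m_1,m_2)=(m,0)$. By Proposition \ref{count} it is enough to find words of length $O(m)$ with $W=1$ on a fixed set of positive measure. The finitely many elements named below are included among the generators.

\smallskip
{\it The group $2V$.} Write both coordinates in binary. A canonical map on a cell of level $d$ replaces the first $d_i$ digits of the $i$-th coordinate by a fixed string, and copies the rest. Let $\beta$ be the baker's map, which removes the first digit of the first coordinate and puts it in front of the second. Let $\lambda$ and $\mu$ change the first digit of the first and of the second coordinate, respectively. The word $a=\beta^m\lambda\beta^{-m}$ changes only digit $m+1$ of the first coordinate, so $w=a\mu a^{-1}\mu^{-1}$ represents the identity.

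After the four subwords $a,\mu,a^{-1},\mu^{-1}$, the pair $(\chi_1,\chi_2)$ has the values
\begin{equation}\label{square}
(1,0),\quad(1,1),\quad(0,1),\quad(0,0).
\end{equation}
Every prefix of $a$ just places a string in front of the second coordinate, so $\chi_2=0$ along $a$. Along $a^{-1}$ a string is placed in front of the second coordinate after its first digit has been changed, so $\chi_2=1$. Therefore only the letters $\mu^{\pm1}$ contribute, and $W(w,x)=1$ for all $x$.

\smallskip
{\it Stein's groups.} Put $q=n_2$. Suppose that $x\notin A$, that $g$ agrees near $x$ with the affine map $\gamma$, and put $y=\zz\gamma^{-1}$. On a small cell of length $1/N$ around $x$, the map $g$ is canonical exactly when $y\subset\frac1N\zz$. The cell can be made small by raising either coordinate of its level. Hence
\begin{equation}\label{criterion}
\chi_1(g,x)=0\iff y\subset 2^{-m}\zz[1/q],\qquad \chi_2(g,x)=0\iff y\subset\zz[1/2].
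\end{equation}

Any two intervals with endpoints in $A$ are unions of intervals with lengths in $P$, and by halving we can make the numbers of pieces equal. So all the partial maps below extend to elements of $F_{2,q}$. Fix an integer $b$ with $q2^{-b}+q^{-b}\le1/8$, put $J=[1/16,1/8]$, and choose
$$
\begin{array}{ll}
\alpha\colon x\mapsto2x\ \text{ on }[0,\tfrac14],\qquad&\lambda\colon x\mapsto x+2^{-b}\ \text{ on }[\tfrac1{16q},\tfrac14],\\[4pt]
\beta\colon x\mapsto x/q\ \text{ on }[0,\tfrac12],&\mu\colon x\mapsto x+q^{-b}\ \text{ on }[\tfrac1{16},\tfrac14].
\end{array}
$$
Choose also $\nu$ supported in $J$ which translates some subinterval $J'$ by $q^{-b'}$, where $b'>b$.

Form a word $\rho$ by writing $\alpha$ a total of $m$ times, following it by $\beta$ whenever the slope at $0$ has come to exceed $1$. Every prefix of $\rho$ is linear on $[0,1/4]$, and $\rho$ has slope $\sigma=2^mq^{-r}\in(1/q,1]$ there, for some $r\ge 0$. Put
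$$
a=\rho\lambda\rho^{-1},\qquad\theta=2^{-b}/\sigma=q^r2^{-m-b}<q2^{-b}.
$$
Then $a$ translates $[1/16,1/4-\theta]$ by $\theta$. By the choice of $b$, the word $w=a\mu a^{-1}\mu^{-1}$ fixes $J$ pointwise. So $w'=w\nu w^{-1}\nu^{-1}$ represents the identity, and its length is at most $16m+10$.

Let $x\in J'\setminus A$. At the ends of the subwords $a^{\pm1}$, $\mu^{\pm1}$ and $\nu^{\pm1}$, the prefix of $w'$ is near $x$ a translation by a sum $z$ of some of the numbers $\theta$, $q^{-b}$ and $q^{-b'}$. By \eqref{criterion}, $\chi_1=1$ exactly when $\theta$ occurs in the sum, and $\chi_2=1$ exactly when $q^{-b}$ or $q^{-b'}$ occurs. Within a subword $a^{\pm1}$ that starts from the translation by $z$, the prefixes have the form $x\mapsto 2^iq^{-j}(x+z')$, with $i,j\ge0$ and $z'-z\in\{0,\pm\theta\}$. For these $y\subset -z+\zz[1/2]$, so $\chi_2$ is constant along the subword.

Thus $w$ runs through the values \eqref{square} and contributes $1$. At both ends of $\nu$ and of $\nu^{-1}$ we have $\chi_1=0$, and along $w^{-1}$ we have $\chi_2=1$ throughout. Hence $W(w',x)=1$.
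\end{proof}

\section{From tilings to words}\label{words}

For the upper bounds we fill loops in $X$, so we need to relate this graph to the Cayley graph. Call a tree \emph{binary} if all its carets have type $1$. The elements of $G$ with binary diagrams form a subgroup $H$, which is a copy of $F$, $T$ or $V$. We use the following known facts.

\begin{thm}[\cite{guba1}; \cite{bcs,bcst,birget1}]\label{known}
The groups $F$, $T$ and $V$ have polynomially bounded Dehn functions. In each of them, an element with a diagram of $N$ leaves has word length $O(N\log N)$.
\end{thm}

We assume that the presentation of $G$ contains one of $H$. An \emph{$H$-path} is a path in the Cayley graph labelled by a shortest word in the generators of $H$.

A \emph{packing} of a tiling $v$ is an element $g\in G$ such that $v=\{g\kappa_C\}$, with $C$ running over the leaves of a binary tree. Every tiling has one, by the gluing described in Section \ref{comb}. If $g$ and $g'$ are packings of $v$, then $g^{-1}g'\in H$ has a diagram with $|v|$ leaves. So a polygon of $H$-paths joining boundedly many packings of $v$ has area polynomial in $|v|$.

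Let $s_i\in G$ map the leaves of a caret of type $i$ canonically, in order, to those of a fixed binary tree. For a cell $C$, let $s_{i,C}$ be $\kappa_Cs_i\kappa_C^{-1}$ on $C$ and the identity elsewhere, and fix a word for it.

Choose a packing $\pi(v)$ for each tiling $v$, and note that $\pi(\{g\})=g$. Consider an edge of $X$ from $v$ to $v'$ that splits a tile $\psi$ by a caret of type $i$. Take a packing $g$ of $v$ in which $\psi=g\kappa_C$ and the leaf $C$ is at most $b$ carets from the root. This is always possible with $b=2$. Then $gs_{i,C}$ is a packing of $v'$. We call the path
$$
\pi(v)\longrightarrow g\longrightarrow gs_{i,C}\longrightarrow\pi(v')
$$
a \emph{$b$-realisation} of the edge, where the outer arrows are $H$-paths.

\begin{lem}\label{real}
For fixed $b$, two $b$-realisations of the same edge form a loop of area polynomial in $|v|$.
\end{lem}

\begin{proof}
Let them be given by $(g,C)$ and $(g',C')$. The element $h=g^{-1}g'\in H$ maps $C$ canonically to $C'$, so $s_{i,C}h=hs_{i,C'}$. Up to two triangles of $H$-paths, the loop is this relation.

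There are finitely many possible pairs $(C,C')$. For each of them fix $h_1\in H$ mapping $C$ canonically to $C'$. Then $h_0=hh_1^{-1}$ fixes $C$ pointwise and has a diagram with $|v|+O(1)$ leaves. The pointwise stabiliser of $C$ in $H$ is a product of at most two copies of $F$, or a copy of $V$, supported on the complement of $C$. By Theorem \ref{known}, $h_0$ is a word of polynomial length in a fixed finite generating set of this stabiliser, and rewriting $h$ as that word followed by $h_1$ has polynomial cost. Each generator of the stabiliser commutes with $s_{i,C}$, and $s_{i,C}h_1=h_1s_{i,C'}$. These are finitely many relations, so each application of them has bounded cost.
\end{proof}

Fix a $2$-realisation of every edge. This projects paths in $X$ to paths in the Cayley graph, and we define the \emph{area} of a loop in $X$ to be the area of its projection. If a loop bounds a disc that is subdivided into smaller loops, its area is at most the sum of theirs.

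\begin{prop}\label{short}
For fixed $b$, a loop of length at most $b$ in $X$ that passes through a tiling with $N$ tiles has area polynomial in $N$.
\end{prop}

\begin{proof}
At most $b(n+1)$ tiles are involved in the edges of the loop, and all other tiles are common to all its vertices. For $F_{n_1,\dots,n_k}$ and $T_{n_1,\dots,n_k}$, the common tiles form boundedly many runs of consecutive tiles. For the other groups we treat them as a single run. Merge each run into one tile by means of a binary tree, in the same way at every vertex.

This gives a loop in $X$ whose vertices have boundedly many tiles, so its projection has bounded length and bounded area. A packing of a vertex of the new loop is also a packing of the corresponding old vertex. Hence the realisations of the new edges, extended by $H$-paths, give $b'$-realisations of the old edges, with $b'$ depending only on $b$. The two projected loops therefore differ by at most $b$ loops as in Lemma \ref{real} and boundedly many polygons of $H$-paths between packings.
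\end{proof}

\section{The exponential upper bound}\label{upper}

We can now estimate the cost of passing between two forests for the same subdivision.

\begin{lem}\label{forests}
There is an increasing polynomial $Q$ such that two splitting paths from $v$ to $u$, of depth at most $D$, form a loop of area at most $Q(n^D|v|)$.
\end{lem}

\begin{proof}
Put $M=n^D|v|$. By Lemma \ref{mono} we can extend both paths by the same path to $v^{(D)}$, so assume that $u=v^{(D)}$. Every tiling that occurs below has at most $M$ tiles, and every forest has fewer than $M$ carets.

Two orders of the carets of one forest differ by at most $M^2$ interchanges of consecutive carets that split different tiles. Each interchange is a loop of length $4$. Given a basic move, we can order the carets so that those involved are consecutive, and then the move is a loop of length $n_i+n_j+2$. Finally, all leaves have level $D$, so Proposition \ref{switch}, applied from the roots downwards, turns the first forest into the second with at most $M^2$ basic moves. In total we use $O(M^4)$ loops of bounded length, and Proposition \ref{short} applies to each.
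\end{proof}

\begin{prop}\label{links}
A loop made of $r$ links of depth $D$, starting at a tiling with $N$ tiles, has area at most $2r\,Q(Nn^{3rD})$.
\end{prop}

\begin{proof}
Write the links as $v_j\Rightarrow z_j\Leftarrow v_{j+1}$ for $0\le j<r$, with $v_r=v_0$. By Lemma \ref{mono} and \eqref{interleave},
$$
z_j\Rightarrow v_j^{(D)}\Rightarrow v_{j-1}^{(2D)}\Rightarrow\dots\Rightarrow v_0^{((j+1)D)}\Rightarrow v_0^{(rD)},
$$
with total depth at most $(r+j)D$. So each $v_j$ and each $z_j$ has a splitting path of depth at most $2rD$ to $v_0^{(rD)}$. In particular, these tilings have at most $Nn^{rD}$ tiles. The paths cone off the loop by $2r$ triangles, each consisting of two splitting paths with the same ends. Apply Lemma \ref{forests}.
\end{proof}

Let $w$ be a word of length $m$ representing the identity, with prefixes $g_0,\dots,g_m$. Join $\{g_j\}$ to $\{g_{j+1}\}$ by the link of depth $c$ coming from a diagram of the corresponding letter, and call the resulting loop $\hat w$. Each link projects to a path of bounded length from $g_j$ to $g_{j+1}$. Hence
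\begin{equation}\label{lift}
\Area(w)\le\Area(\hat w)+O(m).
\end{equation}

\begin{thm}\label{exp}
The groups $F_{2,q}$, $T_{2,q}$ and $V_{2,q}$, for odd $q\ge3$, and the group $2V$ have exponential Dehn function.
\end{thm}

\begin{proof}
Theorem \ref{low} is the lower bound. By \eqref{lift} and Proposition \ref{links}, we have $\delta(m)\le 2m\,Q(n^{3cm})+O(m)$.
\end{proof}

\section{Three or more types of carets}\label{three}

In this section we are in setting (S). We will use Proposition \ref{links} only for quadrilaterals of links of bounded depth, for which it gives a bound polynomial in the number of tiles. To keep that number small, we split tiles only near the breakpoints.

Let $B$ be a finite subset of $A$. It cuts the line into intervals, which we take closed on the left and open on the right. A tile is \emph{good} if its domain lies in one of them. Subtiles of good tiles are good. Let $R_t(v)$ be obtained from $v$ in $t$ rounds, each of which replaces every tile that is not good by its subtiles of level $(1,\dots,1)$.

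These definitions, and that of closeness, apply equally to tilings of the whole line by intervals, each mapped affinely onto $\Omega$. So do \eqref{interleave} and the next lemma, whose proofs work tile by tile.

\begin{lem}\label{prune}
If $v$ and $v'$ are $D$-close, then $R_t(v)$ and $R_t(v')$ are $6D$-close for all $t$.
\end{lem}

\begin{proof}
Fix a point $x$, and let $\psi_e$ and $\psi'_e$ be the tiles of $v^{(e)}$ and $v'^{(e)}$ whose domains contain $x$. By \eqref{interleave}, $\psi_{e+D}$ is a subtile of level at most $2D$ of $\psi'_e$, and the same holds with the roles exchanged. The tile of $R_t(v)$ at $x$ is $\psi_\sigma$, where $\sigma$ is the least $e$ such that $\psi_e$ is good or $e=t$. Define $\sigma'$ likewise. Since subtiles of good tiles are good, $|\sigma-\sigma'|\le D$.

It follows that $\psi_{\sigma+2D}$ is a subtile of level at most $2D$ of $\psi_{\sigma'+D}$, hence of level at most $4D$ of $\psi'_{\sigma'}$. This holds for all $x$, so Lemma \ref{mono} gives
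$$
R_t(v)\Rightarrow R_t(v)^{(2D)}\Rightarrow R_t(v')^{(4D)},
$$
with total depth at most $6D$.
\end{proof}

A \emph{lattice} is a set $y=l+p\zz$ with $l\in A$ and $p\in P$. Its \emph{mesh} is $p$. We identify it with the tiling of the line by the intervals between its consecutive points, so that $y^{(e)}=l+pn^{-e}\zz$.

Put $A_i=\zz[n_i/n]$, the ring in which all the $n_j$ except $n_i$ are inverted. The cosets $l+n_i^{-e}A_i$, for $l\in A$ and $e\in\zz$, are the vertices of a tree $\mathcal T_i$, in which each coset is joined to the one with exponent $e+1$ that contains it. Give this vertex the height $h_i=e\log n_i$, and extend $h_i$ linearly over the edges. Each vertex has one neighbour above it and $n_i$ below it.

By coprimality, $A/\zz\cong\prod_iA/A_i$. After scaling by elements of $P$, this shows that
$$
l+p\zz\longmapsto(l+pA_1,\dots,l+pA_k)
$$
is a bijection from the lattices to the vertices of $Y=\mathcal T_1\times\dots\times \mathcal T_k$. We give $Y$ the sum metric. The affine group $A\rtimes P$ acts on it by isometries, and the height $h=\sum h_i$ of a lattice is $-\log p$. Moving up an edge of $\mathcal T_i$ splits every tile by a caret of type $i$. A geodesic in $\mathcal T_i$ first goes up and then down, so lattices at distance at most $D$ are $D$-close.

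The next lemma is the only place where $k\ge3$ is used.

\begin{lem}\label{horo}
Let $k\ge3$. For every $b$ there is an integer $K$ with the following property. Let $y_0,\dots,y_m=y_0$ be lattices of mesh at least $\varepsilon$, with consecutive ones at distance at most $b$, and put $M=Km^2$. Then there are lattices $y_{j,t}$, for $0\le j,t\le M$, such that:
\begin{enumerate}
\item $y_{j,0}=y_{\lfloor jm/M\rfloor}$, $y_{0,t}=y_{M,t}$, and $y_{j,M}$ does not depend on $j$;
\item adjacent entries of the array are at distance at most $K$;
\item all entries have mesh at least $\varepsilon/K$ and are within distance $Km$ of $y_0$.
\end{enumerate}
\end{lem}

\begin{proof}
Join consecutive lattices by shortest edge paths. This gives a loop $[0,m]\to Y$ of length $L\le bm$, on which $h\le-\log\varepsilon+O(1)$. We contract it in three steps without increasing the maximum of $h$. Choose an integer $E=O(m)$ with $E\log2\ge kL\log n$. For each vertex $z$ of each tree, choose a descending path of $E$ edges from $z$ to a vertex $z^\downarrow$.

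First move every vertex of the loop down its chosen path in the first coordinate. An edge that does not change the first coordinate moves rigidly. An edge that changes it from $z$ to $z'$ is stretched to the path $z^\downarrow,\dots,z,z',\dots,z'^\downarrow$, with all other coordinates constant. Push this path down the chosen path in the second coordinate, keeping its ends fixed by inserting copies of that descending path at both ends. No point of this homotopy is higher than the top of the edge it came from. Every point of the new loop satisfies
\begin{equation}\label{heights}
h_i\le h_i(y_0)+L\log n\quad\text{for all $i$},
\end{equation}
and for $i=1$ or for $i=2$ it does so with a margin of at least $E\log2$.

Next, let $z_3$ be the third coordinate of $y_0$, and move the third coordinate of every point along a geodesic to $z_3^\downarrow$. The sets defined by \eqref{heights} contain the subtrees in which we move, so these inequalities persist, and so does the margin. By the choice of $E$, we have $h\le h(y_0)$ throughout.

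Finally, move all other coordinates along geodesics to those of $y_0$. The inequalities \eqref{heights} again persist, and the margin is now provided by the third coordinate.

All the paths used have length $O(m)$, so we obtain an $O(m)$-Lipschitz homotopy $[0,m]\times[0,1]\to Y$ that stays within distance $O(m)$ of $y_0$. Sample it at the points $(jm/M,t/M)$, replace each sample by a nearest vertex, and replace the row $t=0$ by the one prescribed in (1). These replacements move points a bounded distance, so all conditions hold if $K$ is large enough.
\end{proof}

\begin{thm}\label{poly}
Let $k\ge3$, and let $n_1=2,n_2,\dots,n_k\ge2$ be pairwise coprime. Then $F_{n_1,\dots,n_k}$, $T_{n_1,\dots,n_k}$ and $V_{n_1,\dots,n_k}$ have polynomially bounded Dehn function.
\end{thm}

\begin{proof}
Let $w$ have length $m$ and represent the identity, with prefixes $g_0,\dots,g_m$. By \eqref{lift} it suffices to bound the area of $\hat w$. Let $B$ consist of $0$, $1$ and all breakpoints and discontinuities of the $g_j$. Each letter adds boundedly many points, so $|B|=O(m)$, and $B\subset n^{-cm}\zz$ by Lemma \ref{canon}. Let $\mathcal I$ be the set of intervals into which $B$ cuts $\Omega$.

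\smallskip
{\it Passing to good tiles.} Consider the array of tilings $R_t(\{g_j\})$, for $0\le j\le m$ and $0\le t\le2cm$. The tile $g_j\kappa_C$ is good exactly when $C$ lies in one of the intervals $Ig_j$, $I\in\mathcal I$, and these intervals partition $\Omega$. So each round splits at most $|B|$ tiles, and every tiling in the array has $O(m^2)$ tiles. By Lemma \ref{canon} the endpoints of the $Ig_j$ lie in $n^{-2cm}\zz$, so all tiles are good when $t=2cm$.

Adjacent entries are $6c$-close, by Lemma \ref{prune}. Join them by links, using $\hat w$ for $t=0$ and the same links in the identical columns $j=0$ and $j=m$. This gives an annulus of $O(m^2)$ quadrilaterals, each of polynomial area by Proposition \ref{links}. It remains to fill the loop in the last row.

\smallskip
{\it Passing to lattices.} Let $I\in\mathcal I$. For a lattice $y$, split the tiles of $y$ that contain an endpoint of $I$ in their interior, in rounds as above, until none is left. Let $R_I(y)$ be the set of resulting tiles inside $I$. Equivalently, it consists of the maximal tiles inside $I$ among those of all the $y^{(e)}$, $e\ge0$.

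On $I$ the element $g_j$ agrees with an affine map $\gamma_j$. Put $y_j^I=\zz\gamma_j^{-1}$. The tiles of $\{g_j\}^{(e)}$ inside $I$ are exactly those of $(y_j^I)^{(e)}$, and therefore
$$
R_{2cm}(\{g_j\})=\bigcup_{I\in\mathcal I}R_I(y_j^I).
$$
We have $y_0^I=y_m^I=\zz$. Since $Ig_j\subset[0,1)$, the mesh of $y_j^I$ is at least the length $|I|$. The maps $\gamma_j^{-1}\gamma_{j+1}$ are affine pieces of generators, of which there are finitely many, so consecutive lattices are at bounded distance. Lemma \ref{horo}, with $\varepsilon=|I|$, now gives an array $y^I_{j,t}$, where $K$ and $M$ are the same for all $I$.

\smallskip
{\it Filling.} Put
$$
v_{j,t}=\bigcup_{I\in\mathcal I}R_I(y^I_{j,t}).
$$
This is a partition of $\Omega$ into intervals with endpoints in $A$ and lengths in $P$, each mapped affinely onto $\Omega$, so it is a tiling. Adjacent entries are $6K$-close, by Lemma \ref{prune} applied on the line for each $I$, with the two endpoints of $I$ in place of $B$.

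To count tiles, let $y=y^I_{j,t}$. At most $K$ tiles of $y$ lie inside $I$. As $y$ is within distance $Km$ of $\zz$, the lattice $y^{(e)}$ contains $n^{-cm}\zz$ once $e\ge(K+c)m$. So there are $O(m)$ rounds, each splitting at most two tiles. Thus $|R_I(y)|=O(m)$ and $|v_{j,t}|=O(m^2)$.

The row $t=0$ is the loop to be filled, with repeated vertices. The row $t=M$ is constant, and the columns $j=0$ and $j=M$ agree. Joining adjacent entries by links, we obtain a disc of $M^2=O(m^4)$ quadrilaterals, each of polynomial area by Proposition \ref{links}.
\end{proof}

Combining Theorems \ref{known}, \ref{exp} and \ref{poly} with the quasi-isometry invariance of the Dehn function gives the following.

\begin{cor}
None of $F_{2,3}$, $T_{2,3}$, $V_{2,3}$ and $2V$ is quasi-isometric to any of $F$, $T$, $V$, $F_{2,3,5}$, $T_{2,3,5}$ and $V_{2,3,5}$.
\end{cor}

\section{Conclusions and future directions}

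With two types of carets, a short word can go deep in one type while retreating in the other, so that an interval or rectangle of definite size keeps its size throughout. Filling the resulting relation forces both types to be deep at once. An element can do this only on an exponentially small set, so exponentially many elements are needed. A third type provides a direction in which to retreat while the other two are being interchanged, and in Stein's groups this removes the obstruction.

We have made no attempt to optimise the degree in Theorem \ref{poly}.

\begin{question}
Is the Dehn function of $F_{2,3,5}$ quadratic?
\end{question}

The analogy with arithmetic groups suggests that for larger $k$ the exponential behaviour reappears in a higher dimension.

\begin{question}
Is the filling function of $F_{n_1,\dots,n_k}$ exponential for cycles of dimension $k-1$, and polynomial for cycles of lower dimension? In particular, is $k$ a quasi-isometry invariant?
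\end{question}

We assumed that one arity is $2$ in order to quote Theorem \ref{known}, and we have not treated the remaining Stein groups. Nor do our arguments determine the Dehn function of $3V$. Proposition \ref{count} needs the change of measure to be controlled by two coordinates of the level, while Section \ref{three} uses the fact that a word of length $m$ has only $O(m)$ affine pieces. By \cite{birget2}, an analogue of Theorem \ref{poly} for $3V$ would imply $\mathrm{NP}=\mathrm{coNP}$.

\begin{question}
Is the Dehn function of $3V$ exponential?
\end{question}

\end{document}
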